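# The Hartshorne–Hirschowitz conjecture on the genus of space curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Halphen's problem asks for the maximal genus $G(d,k)$ of a smooth connected curve of degree $d$ in $\mathbb P^3$ that lies on no surface of degree less than $k$. In 1988 Hartshorne and Hirschowitz conjectured a formula for $G(d,k)$ in "Range B", which is roughly $k^2/3\le d\le k(k-1)$. We prove this conjecture. The proof applies the Bogomolov–Gieseker type inequalities of Bayer–Macrì–Toda to the Harder–Narasimhan factors of the ideal sheaf for a single tilt-stability condition. We also determine the index of speciality of the extremal curves.

## 1. Introduction

We work over $\mathbb C$. The problem of computing $G(d,k)$ goes back to Halphen (1882). No curve exists if $d<(k^2+4k+6)/6$. The remaining degrees are divided into three ranges.

* **Range A:** $(k^2+4k+6)/6\le d<(k^2+4k+6)/3$. Here $G(d,k)\le d(k-1)+1-\binom{k+2}{3}$. Equality is known for $d\ge (k^2+4k+6)/4$ (Fløystad and [BBEM]), and for all $d$ if $k\ge 1.38\cdot10^6$ [BE].
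* **Range B:** $(k^2+4k+6)/3\le d\le k(k-1)$.
* **Range C:** $d>k(k-1)$. This was solved by Gruson and Peskine [GP1].

We state the conjecture for Range B in the notation of [MS]. For $c\in\mathbb Z$ put $\delta(c)=3$ if $c\in\{1,3\}$, $\delta(c)=1$ if $c\equiv2\pmod 3$, and $\delta(c)=0$ otherwise. For $k\ge5$ define the integers
$$A(k,f)=\tfrac13\big(k^2-kf+f^2-2k+7f+12+\delta(2k-f-6)\big),$$
$$B(k,f)=\tfrac13\big(k^2-kf+f^2+6f+11+\delta(2k-f-7)\big).$$
The intervals
$$A(k,f)\le d<A(k,f+1),\qquad k-1\le f\le 2k-6,\tag{1.1}$$
partition the range $A(k,k-1)\le d\le k(k-1)$. This is Range B, apart from the two boundary pairs $(d,k)=(22,6),(34,8)$, which are not part of the conjecture. For $d$ as in (1.1), put $b=\max\{0,\,d-B(k,f)\}$ and
$$G_B(d,k)=d(k-1)+1-\binom{k+2}{3}+\binom{f-k+4}{3}+\frac{b(b+1)}2 .$$
Hartshorne and Hirschowitz constructed smooth connected curves showing that $G(d,k)\ge G_B(d,k)$ [HH, Théorème 5.4]. They conjectured that equality holds.

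### Previous results

Of the $k-4$ values of $f$ in (1.1), the conjecture was known for at most seven (see the account in [MS, §1]):

* $f=k-1,\,k$ (Hartshorne [H2]);
* $f=2k-6$ (Gruson–Peskine [GP2]);
* $f=2k-7$ (Ellia [E]);
* $f=2k-8,\,2k-9$ (Ellia–Strano [ES]);
* $f=2k-10$ (Strano [St]).

Tilt stability was applied to the problem by Sun [Su], who obtained non-sharp bounds, and by Macrì and Schmidt [MS]. The latter reproved the bound in Range C and settled the degree $d=A(k,2k-11)$ for $k\geq31$. They also proved the conjectured bound when $d\le B(k,f)$, under the extra hypothesis that the ideal sheaf is destabilized at or above a specified wall.

### New results

**Theorem A.** *Let $k\ge5$ and let $d,f$ satisfy (1.1). Let $C\subset\mathbb P^3$ be an integral curve of degree $d$ and arithmetic genus $g$ with $H^0(\mathcal I_C(k-1))=0$. Then $g\le G_B(d,k)$. Consequently $G(d,k)=G_B(d,k)$.*

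Together with [GP1] and [BE], this determines $G(d,k)$ for all but finitely many pairs $(d,k)$.

**Theorem B.** *In Theorem A, suppose that $g=G_B(d,k)$.*

1. *We have $H^1(\mathcal I_C(k-1))=0$ and $\max\{j: H^1(\mathcal O_C(j))\ne0\}=f$.*
2. *If $d\ne B(k,f)$, then $H^1(\mathcal I_C(j))=0$ for all $j\ge k-1$. In particular $C$ has maximal rank.*

Part (2) answers the maximal rank part of [BE, Question 2] for these degrees.

### Method

The key idea of [BMT] is that two-term complexes which are semistable for a tilted slope function satisfy strong inequalities for $\mathrm{ch}_2$ and $\mathrm{ch}_3$. Macrì and Schmidt follow the walls for $\mathcal I_C$, and identify destabilizing sheaves of high rank as the main obstacle.

We instead fix one stability condition and use the whole Harder–Narasimhan (HN) filtration. The part of large slope contributes at most $0$ to $\chi(\mathcal I_C(k-1))$, whatever its rank, because it has no $H^0$ and no $H^2$. A theorem of Hartshorne on rank two reflexive sheaves confines the remaining vertices of the HN polygon. The remaining factors are then estimated by the inequality for $\mathrm{ch}_3$. The idea of bounding cohomology through an HN polygon comes from work of Feyzbakhsh [F] and Feyzbakhsh–Li [FL] on K3 surfaces.

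## 2. Tilt stability

We identify the Chern characters $\mathrm{ch}_i$ on $\mathbb P^3$ with rational numbers, and write $\mathcal O=\mathcal O_{\mathbb P^3}$. For $K\in D^b(\mathbb P^3)$ define the additive, integer-valued functions
$$r(K)=\mathrm{ch}_0(K),\quad c(K)=\mathrm{ch}_1(K),\quad y(K)=2\,\mathrm{ch}_2(K)-\mathrm{ch}_0(K),\quad \tilde\chi(K)=\chi(K(-2)).$$
By Riemann–Roch, $\tilde\chi=\mathrm{ch}_3-\frac16\mathrm{ch}_1$. We will often use the increasing function
$$\varphi(t)=t-1/t\qquad(t>0).$$

Let $\mathcal T$ consist of the coherent sheaves all of whose nonzero torsion-free quotients have positive slope. Let $\mathcal F$ consist of the torsion-free sheaves all of whose nonzero subsheaves have slope $\le0$. The tilt $\mathcal B$ is the abelian category of complexes $K$ with $\mathcal H^{-1}(K)\in\mathcal F$, $\mathcal H^0(K)\in\mathcal T$, and no other cohomology sheaves.

We have $c\geq0$ on $\mathcal B$. Put $\nu=y/c$, with $\nu=+\infty$ if $c=0$. An object $K\in\mathcal B$ is *semistable* if $\nu(K')\le\nu(K/K')$ for all subobjects $0\ne K'\subsetneq K$. In particular, a semistable object with $c>0$ has no nonzero subobject with $c=0$. It therefore receives no nonzero map from a sheaf of dimension $\le1$.

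This is the tilt stability of [BMT] for $\omega=\sqrt3H$ and zero $B$-field. In the notation of [BMS, MS] it is the point $(\alpha,\beta)=(1,0)$. We use the following published facts, which are collected in [MS, §2].

* **(T1)** HN filtrations exist in $\mathcal B$. If $K,K'$ are semistable and $\nu(K)>\nu(K')$, then $\mathrm{Hom}(K,K')=0$.
* **(T2)** For $p\ge1$ the object $\mathcal O(-p)[1]$ is semistable, of slope $-\varphi(p)$ [BMT, Proposition 7.4.1].
* **(T3)** Semistable objects satisfy $\Delta:=\mathrm{ch}_1^2-2\,\mathrm{ch}_0\mathrm{ch}_2\ge0$ [BMT, Corollary 7.3.2].
* **(T4)** Semistable objects satisfy $\Delta+4\,\mathrm{ch}_2^2-6\,\mathrm{ch}_1\mathrm{ch}_3\ge0$. This is the inequality conjectured in [BMT] and proved for $\mathbb P^3$ by Macrì [M], in the equivalent form of [BMS, Theorem 4.2].

For a sheaf $E$, Serre duality gives
$$H^2(E(p-4))^*\cong\mathrm{Hom}(E,\mathcal O(-p)[1]).\tag{2.1}$$
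By (T1) and (T2), this group vanishes if $p\ge1$, $E\in\mathcal T$, and all HN factors of $E$ in $\mathcal B$ have slope $>-\varphi(p)$.

**Lemma 2.1.** *Let $K$ be semistable with $m=c(K)>0$ and $w=-y(K)>0$. Define $t>1$ by $\varphi(t)=w/m$. Then*
$$-r(K)\le m/t\qquad\text{and}\qquad 6\tilde\chi(K)\le wt .$$

*Proof.* Put $r=r(K)$ and $p=-2\,\mathrm{ch}_2(K)=w-r$. Then (T3) reads $p(p-w)\le m^2$. The larger root of $X(X-w)=m^2$ is $mt$, so $p\le mt$. Hence $-r=p-w\le m/t$. By (T4),
$$6m\,\tilde\chi(K)=6m\,\mathrm{ch}_3(K)-m^2\le rp+p^2=pw\le mtw.\qquad\square$$

**Lemma 2.2.** *Let $K$ be semistable with $r(K)=0$ and $c(K)=1$. Then $\tilde\chi(K)\le (y(K)^2-1)/8$. If equality holds, then $K$ is a line bundle on a plane.*

*Proof.* Suppose $\mathcal H^{-1}(K)\neq0$. Then $\mathcal H^0(K)\in\mathcal T$ has positive rank, so $c(\mathcal H^0(K))\ge1$. Hence $\mathcal H^{-1}(K)[1]$ is a nonzero subobject with $c=0$, which is impossible.

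So $K$ is a pure two-dimensional sheaf of multiplicity one. That is, $K\cong\mathcal I_{\Gamma/H}(j)$ for a plane $H$ and a finite subscheme $\Gamma\subset H$. Then $y(K)=2j-1$ and $\tilde\chi(K)=j(j-1)/2-\operatorname{length}\Gamma$. $\square$

## 3. Subobjects and quotients of the ideal sheaf

Define $q(0)=q(1)=0$ and
$$q(x)=\tfrac13\big(x^2-4-2\delta(x-4)\big)\qquad(x\ge2).$$
The values for $x=2,\dots,9$ are $0,1,4,5,10,13,20,25$. The function $q$ is integer-valued and nonnegative. For $x\ge2$ it is strictly increasing and satisfies
$$(x^2-10)/3\le q(x)\le (x^2-4)/3.\tag{3.1}$$

We use two theorems of Hartshorne.

* **(R)** ([H1], [H2, Theorem 1.1]; also stated in [MS, §1].) If $F$ is a rank two reflexive sheaf on $\mathbb P^3$ with $c_1=c_1(F)\ge-1$ and $H^0(F)=0$, then $\mathrm{ch}_2(F)\le\frac16c_1^2-\frac23c_1-1-\frac13\delta(c_1)$.
* **(P)** ([H3].) A locally Cohen–Macaulay curve of degree $z$ in $\mathbb P^3$ has arithmetic genus at most $(z-1)(z-2)/2$, with equality only if it is a plane curve.

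Applied to $F=E(-2)$, statement (R) says the following. If $E$ is reflexive of rank two, $c(E)\ge3$ and $H^0(E(-2))=0$, then $y(E)\le q(c(E))$. We extend this to all ranks.

**Lemma 3.1.** *Let $0\neq E\in\mathcal T$ be reflexive, and let $x=c(E)$. Then $y(E)\le x^2-1$. If $H^0(E(-2))=0$, then $y(E)\le q(x)$.*

*Proof.* Consider the HN filtration of $E$ for the ordinary slope. Let its factors $F_i$ have ranks $r_i$, degrees $x_i\ge1$ and slopes $\mu_1>\mu_2>\cdots>0$. The classical Bogomolov inequality gives
$$y(F_i)\le x_i^2/r_i-r_i=x_i\varphi(\mu_i).$$
Thus $y(E)\le x\varphi(\mu_1)\le x\varphi(x)=x^2-1$.

Now assume $H^0(E(-2))=0$. If $\mu_1\le1$, then $y(E)\le0\le q(x)$. So assume $\mu_1>1$. The subsheaf $F_1\subset E$ is saturated, hence reflexive, and $H^0(F_1(-2))=0$. In particular $r_1\ne1$.

If $r_1\ge3$, then $y(E)\le x\varphi(x/3)=(x^2-9)/3\le q(x)+\frac13$. Since $y(E)$ and $q(x)$ are integers, we are done.

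If $r_1=2$, then $x_1\ge3$ and $y(F_1)\le q(x_1)$ by (R). Put $x'=x-x_1$. For $i\ge2$ we have $\mu_i\le\min\{x',x_1/2\}$. If $x'\le1$, this gives $y(E)\le q(x_1)\le q(x)$. If $x'\ge2$, then by (3.1)
$$q(x)-y(E)\ \ge\ \frac{x^2-10}3-\frac{x_1^2-4}3-\frac{x_1x'}2\ =\ \frac{x_1x'}6+\frac{x'^2-6}3\ >\ 0.\qquad\square$$

From now on $C$ is a curve as in Theorem A. We put
$$n=k+1,\qquad I=\mathcal I_C(n)\in\mathcal T\subset\mathcal B.$$
Then $r(I)=1$, $c(I)=n$, $y(I)=n^2-1-2d$ and $H^0(I(-2))=0$.

If $0\to E\to I\to Q\to0$ is exact in $\mathcal B$, then $E$ is a sheaf in $\mathcal T$, and there is an exact sequence of sheaves
$$0\to\mathcal H^{-1}(Q)\to E\to I\to\mathcal H^0(Q)\to0.\tag{3.2}$$
In particular $E$ is torsion-free.

**Proposition 3.2.** *Let $0\to E\to I\to Q\to0$ be exact in $\mathcal B$, with $y(Q)<0$. Then $y(E)\le q(c(E))$. If $c(E)\ge2$, then $r(E)\ge2$.*

*Proof.* We may assume $E\ne0$. Then $x=c(E)$ satisfies $1\le x\le n$. The reflexive hull $E^{**}$ lies in $\mathcal T$, and
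$$y(E)=y(E^{**})-2\,\mathrm{ch}_2(E^{**}/E)\le y(E^{**}).$$
The map $E\to I\subset\mathcal O(n)$ extends to $E^{**}\to\mathcal O(n)$.

Suppose the composite $E^{**}\to\mathcal O_C(n)$ is nonzero. It factors through $E^{**}/E$, and its image has support $C$ because $C$ is integral. So $\mathrm{ch}_2(E^{**}/E)\ge d$. By Lemma 3.1, $y(E)\le x^2-1-2d\le y(I)$. This contradicts $y(Q)<0$.

Therefore $E^{**}$ maps to $I$. The kernel of this map is torsion-free and agrees with $\mathcal H^{-1}(Q)$ outside codimension two, so it lies in $\mathcal F$. Its twist by $-2$ has no sections, and neither does $I(-2)$. Hence $H^0(E^{**}(-2))=0$, and Lemma 3.1 gives $y(E)\le q(x)$. If $r(E)=1$, then $E^{**}=\mathcal O(x)$, and so $x\le1$. $\square$

For certain quotients of rank $-1$ we need a sharper estimate than Lemma 2.1. The inequality below is a case of the rank $\pm1$ bound in [MS]. We give a direct proof that also describes equality.

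**Lemma 3.3.** *Let $K$ be a semistable quotient of $I$ in $\mathcal B$ with $r(K)=-1$ and $1\le m=c(K)\le k-1$. Write $-y(K)=m^2-1-2z$, and assume $z\le k$. Then $z$ is a nonnegative integer and*
$$\tilde\chi(K)\le\binom{m+1}3-mz+\frac{z(z+1)}2 .$$
*If $z=0$, then $K\cong\mathcal O(-m)[1]$. If $z>0$ and equality holds, then $R\mathcal Hom(K,\mathcal O(-m))[1]\cong\mathcal I_Z$ for a plane curve $Z$.*

*Proof.* Use (3.2) with $Q=K$, and put $N=\mathcal H^{-1}(K)$ and $T=\mathcal H^0(K)$. The sheaf $E$ has rank two and $E\to I$ is nonzero, so $N$ has rank one. The sequence $0\to N^{**}/N\to N[1]\to N^{**}[1]\to0$ is exact in $\mathcal B$. So $N^{**}/N$ is a subobject of $K$ with $c=0$, and it vanishes. Thus $N=\mathcal O(-p)$ with $p\ge0$.

The image of $E\to\mathcal O(n)$ has the form $P\cdot\mathcal J(n-s)$. Here $P$ is a form of degree $s=m-p$, and $\mathcal J$ is the ideal of a subscheme of dimension $\le1$. Since $s\le k-1$, the form $P$ does not vanish on $C$. As $C$ is integral, $\mathcal J\subset\mathcal I_C$. Therefore
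$$-y(K)=y(N)+y(\mathcal J(n-s))-y(I)\le p^2-1+(n-s)^2-n^2 .$$
If $s\ge1$, this gives $2z\ge2n-1>2k$, contrary to our assumption. So $p=m$, $\dim T\le1$, and $z=\mathrm{ch}_2(T)$ is a nonnegative integer.

Let $\eta\in\mathrm{Ext}^2(T,\mathcal O(-m))$ be the class of the triangle $\mathcal O(-m)[1]\to K\to T$. For every nonzero subsheaf $T'\subset T$ we have $\eta|_{T'}\ne0$, since otherwise the inclusion of $T'$ would lift to $K$. As $\mathrm{Ext}^2(T',\mathcal O(-m))=0$ for zero-dimensional $T'$, the sheaf $T$ is zero or pure of dimension one. If $z=0$, then $T=0$ and we are done.

Let $z>0$. The functor $\mathcal Ext^2(-,\mathcal O(-m))=R\mathcal Hom(-,\mathcal O(-m))[2]$ is a duality on pure one-dimensional sheaves [HL, §1.1]. Let $L$ be the dual of $T$, so that $\eta\in H^0(L)$. By the previous paragraph, $\eta$ has nonzero image in every nonzero pure one-dimensional quotient of $L$. So $\eta\colon\mathcal O\to L$ has cokernel of finite length. Its image is $\mathcal O_Z$ for a locally Cohen–Macaulay curve $Z$ of degree $z$. By Serre duality and (P),
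$$\tilde\chi(T)=-\chi(L(m-2))\le-\chi(\mathcal O_Z(m-2))\le-(m-2)z-1+\frac{(z-1)(z-2)}2=-mz+\frac{z(z+1)}2 .$$
Adding $\tilde\chi(\mathcal O(-m)[1])=\binom{m+1}3$ gives the inequality. If equality holds, then $L=\mathcal O_Z$ and $Z$ is planar. Dualizing the triangle then identifies $R\mathcal Hom(K,\mathcal O(-m))[1]$ with $\ker(\mathcal O\to\mathcal O_Z)$. $\square$

## 4. Proof of Theorem A

### 4.1. Reformulation

Put $a=f-k+3$ and $B=B(k,f)$. Then $2\le a\le k-3=n-4$. Substituting into the definitions gives
$$A(k,f+1)=B+a,\qquad 2B=n^2+a^2-1-q(n-a-1).\tag{4.1}$$
(The only value of $\delta$ occurring in these identities is $\delta(2k-f-7)$.) Hence $0\le b\le a-1$. Put $u=2b+1$, so that
$$1\le u\le2a-1.$$
Since $\tilde\chi(I)=\chi(\mathcal I_C(k-1))=\binom{k+2}3-d(k-1)-1+g$, the inequality $g\le G_B(d,k)$ is equivalent to
$$\tilde\chi(I)\le\Phi,\qquad\text{where }\ \Phi:=\frac{a^3-a}6+\frac{u^2-1}8 .$$

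**Lemma 4.1.** *Let $Q$ be a quotient of $I$ in $\mathcal B$ with $y(Q)<0$.*

1. *If $c(Q)\le a+2$, then $r(Q)\le-1$.*
2. *If $c(Q)\ge a+1$, then $-y(Q)\le a^2+2(d-B)$. The inequality is strict if $c(Q)\ge a+2$.*

*Proof.* Let $E$ be the kernel of $I\to Q$, and apply Proposition 3.2. In (1) we have $c(E)\ge n-a-2\ge2$, so $r(E)\ge2$. In (2), using (4.1),
$$-y(Q)=y(E)-y(I)\le q(n-c(Q))+2d+1-n^2\le q(n-a-1)+2d+1-n^2=a^2+2(d-B).$$
The second inequality is strict if $c(Q)\ge a+2$, because $n-a-1\ge3$. $\square$

### 4.2. The Harder–Narasimhan filtration

Write the HN filtration of $I$ in $\mathcal B$ in decreasing order:
$$I=E_0\supset E_1\supset E_2\supset\cdots,\qquad K_i=E_{i-1}/E_i,\qquad\nu(K_1)<\nu(K_2)<\cdots.$$
Let $K_1,\dots,K_\ell$ be the factors of slope $\le-\varphi(2)=-3/2$.

By (2.1), $H^2(E_\ell(-2))=0$. Since $\mathcal O(2)\in\mathcal B$, we also have
$$H^0(E_\ell(-2))=\mathrm{Hom}(\mathcal O(2),E_\ell)\subset\mathrm{Hom}(\mathcal O(2),I)=0.$$
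Hence $\tilde\chi(E_\ell)\le0$, and
$$\tilde\chi(I)\le S:=\sum_{i=1}^\ell\tilde\chi(K_i).\tag{4.2}$$
We will prove $S\le\Phi$. If $\ell=0$, then $S=0<\Phi$. So assume $\ell\ge1$.

For $1\le i\le\ell$ put $m_i=c(K_i)$ and $w_i=-y(K_i)$, and define $t_i$ by $\varphi(t_i)=w_i/m_i$. Then $t_1>\dots>t_\ell\ge2$. By Lemma 2.1 and the bound $1/t_i\le\frac12$,
$$6\tilde\chi(K_i)\le w_it_i,\qquad -r(K_i)\le\frac{m_i}{t_i},\qquad t_i\le\frac{w_i}{m_i}+\frac12 .\tag{4.3}$$
Each quotient $Q_i=I/E_i$ with $1\le i\le\ell$ has $y(Q_i)<0$, so Lemma 4.1 applies to it. Taking $i=1$ and using (4.3), we get
$$m_1\le a+2\quad\Longrightarrow\quad r(K_1)\le-1\ \text{ and }\ t_1\le m_1.\tag{4.4}$$

Let $M=\sum_{i\le\ell} m_i$ and $W=\sum_{i\le\ell} w_i$. We claim that
$$W\le a^2-1+u,\qquad\text{and}\qquad W\le a^2-2+u\ \text{ unless }M=a+1.\tag{4.5}$$
If $M\ge a+1$, this follows from Lemma 4.1(2) for $Q_\ell$, since $2(d-B)\le u-1$. If $M\le a$, then $t_1\le a$ by (4.4), so $W\le M\varphi(t_1)\le a^2-1$. This proves (4.5).

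We now distinguish four cases according to $K_1$.

### 4.3. Two cases with strict inequality

**Case 1: $t_1\le a-\frac12$.** Then $a\ge3$, since $t_1\ge2$. By (4.3) and (4.5), $6S\le(a-\frac12)(a^2-1+u)$. Minimizing over real $u$ in the second step, we get
$$6(\Phi-S)\ \ge\ \frac{a^2}2-\frac54+\frac34u^2-\Big(a-\frac12\Big)u\ \ge\ \frac{a^2}2-\frac54-\frac13\Big(a-\frac12\Big)^2=\frac{(a-2)(a+4)}6>0 .$$

**Case 2: $m_1\ge a+2$.** By (4.5), $W\le\sigma:=a^2-2+u$. If $a=2$, then $\sigma\le5<6\le\frac32m_1\le w_1$, which is impossible. So $a\ge3$.

Define $\tau>1$ by $\varphi(\tau)=\sigma/(a+2)$. Then $t_1\le\tau$ and $\sigma/\tau<a+2$, so
$$6S\le\sigma\tau=\frac{\sigma^2}{a+2}+\frac\sigma\tau<\frac{\sigma^2}{a+2}+a+2 .$$
We have $\sigma=(a+2)(a-2)+(u+2)$. Moreover $1\le u\le2a-1$ gives
$$\frac{(u+2)^2}{a+2}\le\frac{2(u+2)^2}{u+5}\le2u+1.$$
Therefore
$$6S<(a+2)(a-2)^2+2(a-2)(u+2)+(2u+1)+(a+2)=a^3-2a^2+a+3+2(a-1)u .$$
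Minimizing over $u$ again, and using $a\ge3$,
$$6(\Phi-S)>2a(a-1)-\frac{15}4+\frac34u^2-2(a-1)u\ \ge\ \frac23(a-1)(a+2)-\frac{15}4>0 .$$

### 4.4. The remaining cases

Assume now that $t_1>a-\frac12$ and $m_1\le a+1$. By (4.4), $m_1\in\{a,a+1\}$ and $r(K_1)\le-1$. Since $2t_1>2a-1\ge a+1\ge m_1$, (4.3) forces $r(K_1)=-1$.

Write $w_1=m_1^2-1-2z$. By (4.3), $w_1>m_1(a-1)$. This gives $2z<2a+1$ if $m_1=a+1$, and $2z<a-1$ if $m_1=a$. As $a\le k-3$, Lemma 3.3 applies. Thus $z$ is a nonnegative integer and
$$\tilde\chi(K_1)\le\binom{m_1+1}3-m_1z+\frac{z(z+1)}2 .\tag{4.6}$$
Put $W'=W-w_1$ and $S'=S-\tilde\chi(K_1)$.

**Lemma 4.2.** *In this situation, if $\ell\ge2$, then $S'\le(W'^2-1)/8$. If moreover $m_2=1$, then $r(K_2)=0$.*

*Proof.* Suppose $m_2\ge2$. Then $W'\ge w_2\ge3$, and $t_2\le(W'+1)/2$ by (4.3). So
$$S'\le \frac{t_2W'}6\le\frac{W'(W'+1)}{12}\le\frac{W'^2-1}8 .$$

Suppose $m_2=1$. Then $r(K_2)\ge0$ by (4.3). Since $c(Q_2)\le a+2$, Lemma 4.1(1) gives $-1+r(K_2)=r(Q_2)\le-1$. So $r(K_2)=0$, and Lemma 2.2 applies to $K_2$. For $3\le i\le\ell$ we have $t_i<t_2\le w_2+\frac12\le\frac32w_2$. Hence
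$$S'\le\frac{w_2^2-1}8+\frac{w_2(W'-w_2)}4\le\frac{W'^2-1}8.\qquad\square$$

**Case 3: $m_1=a+1$.** Here $z\le a$. Put $v=2(a-z)+1\ge1$. Then $w_1=a^2-1+v$, so $v+W'\le u$ by (4.5). Inequality (4.6) becomes
$$\tilde\chi(K_1)\le\frac{a^3-a}6+\frac{v^2-1}8 .$$
If $\ell=1$, this gives $S\le\Phi$. If $\ell\ge2$, then Lemma 4.2 and the inequalities
$$(v^2-1)+(W'^2-1)<(v+W')^2-1\le u^2-1$$
give $S<\Phi$.

**Case 4: $m_1=a$.** Here $2z+2\le a$. We have $t_1\le a$ by (4.4), and $W'\le u+2z$ by (4.5). From (4.6), Lemma 4.2 and (4.3) we obtain
$$\tilde\chi(K_1)\le\frac{a^3-a}6-\frac{z(2a-z-1)}2,\qquad S'\le\frac{(u+2z)^2-1}8,\qquad S'\le\frac{a(u+2z)}6 .$$
The two bounds on $S'$ also hold if $\ell=1$, since then $S'=0$. The first bound on $S'$ gives
$$\Phi-S\ge\frac{z\,(2a-1-u-2z)}2 .$$
So $S\le\Phi$ if $z=0$, and $S<\Phi$ if $z>0$ and $u+2z<2a-1$.

Finally let $z>0$ and $2z\ge2a-1-u$. Then $a\ge4$. Since $z+1\le a/2$, we have $z(2a-z-1)/2\ge3az/4$. The second bound on $S'$ now gives
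$$24(\Phi-S)\ge3u^2-3-4au+10az\ge3u^2-9au+10a^2-5a-3=3\Big(u-\frac{3a}2\Big)^2+\frac{13}4a^2-5a-3>0 .$$

In every case $S\le\Phi$, so $g\le G_B(d,k)$ by (4.2). The curves of [HH, Théorème 5.4] attain this bound. This proves Theorem A. $\blacksquare$

## 5. Proof of Theorem B

Suppose $g=G_B(d,k)$. Put $E=E_\ell$ and $Q=Q_\ell$. Then $S=\Phi$ and $\tilde\chi(E)=0$. Equality in Section 4 can occur only in Case 3 with $\ell=1$, or in Case 4 with $z=0$. We claim that one of the following holds.

* **(i)** $\ell=1$, $M=a+1$, $W=a^2-1+u$, and $R\mathcal Hom(K_1,\mathcal O(-a-1))[1]\cong\mathcal I_Z$ for a plane curve $Z$.
* **(ii)** $\ell=2$, $M=a+1$, $W=a^2-1+u$, $K_1=\mathcal O(-a)[1]$, and $K_2$ is a line bundle on a plane.
* **(iii)** $\ell=1$, $u=1$, and $K_1=\mathcal O(-a)[1]$.

In Case 3, equality forces $v=u$, hence $z\ge1$, and it forces equality in (4.6). So Lemma 3.3 gives (i).

In Case 4 we have $K_1=\mathcal O(-a)[1]$ and $S'=(u^2-1)/8$. If $\ell=1$, this is (iii). If $\ell\ge2$, then Lemma 4.2 forces $W'=u$, so $M=a+1$ by (4.5). Thus $\ell=2$ and $m_2=1$, and Lemmas 4.2 and 2.2 give (ii). This proves the claim.

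In all three cases $H^1(Q(j))=0$ for every $j$. This is clear in (ii) and (iii). In (i), Serre duality gives $H^1(K_1(j))^*\cong H^1(\mathcal I_Z(a-j-3))$, which vanishes because $Z$ is a complete intersection. Therefore
$$H^1(E(j))\to H^1(I(j))\quad\text{is surjective for all }j.\tag{5.1}$$

*Proof of (1).* We know that $H^0(E(-2))=H^2(E(-2))=0$ and $\chi(E(-2))=0$. Hence $H^1(E(-2))=0$, and $H^1(\mathcal I_C(k-1))=0$ by (5.1).

For $p\ge a$, (2.1) gives
$$H^1(\mathcal O_C(f+p-a))^*\cong\mathrm{Hom}(I,\mathcal O(-p)[1]).$$
In all three cases $t_1<a+1$, so this group vanishes for $p\ge a+1$. For $p=a$ it contains $\mathrm{Hom}(K_1,\mathcal O(-a)[1])$. The latter is clearly nonzero in (ii) and (iii), and equals $H^0(\mathcal I_Z(1))\ne0$ in (i). This proves (1).

*Proof of (2).* We first show that all HN factors of $E$ have positive slope. Otherwise $K_{\ell+1}$ exists, with $c(K_{\ell+1})\geq1$ and $y(K_{\ell+1})\le0$. The quotient $Q'=I/E_{\ell+1}$ then has $c(Q')>M$ and $-y(Q')\ge W$.

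If $d>B$, then $u\geq3$, so we are in case (i) or (ii). Then $c(Q')\ge a+2$ and $-y(Q')\ge a^2+2(d-B)$. If $d<B$, then $c(Q')\ge a+1$ and $-y(Q')\ge a^2-1>a^2+2(d-B)$. Both conclusions contradict Lemma 4.1(2).

So (2.1) with $p=1$ gives $H^2(E(-3))=0$. Also $H^3(E(-4))^*=\mathrm{Hom}(E,\mathcal O)=0$, because $E\in\mathcal T$. Together with $H^1(E(-2))=0$, this says that $E$ is $(-1)$-regular in the sense of Castelnuovo–Mumford. Hence $H^1(E(j))=0$ for all $j\ge-2$. By (5.1), $H^1(\mathcal I_C(j))=0$ for all $j\ge k-1$. $\blacksquare$
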